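\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{property}{Property}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\poly}{\operatorname{poly}}

\title{Frequent Directions for Every Kernel:\\ Deterministic Sketching Beyond Quadratic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Frequent Directions approximates a sum of squared inner products with $O(1/\eps)$ vectors, where sampling needs $1/\eps^2$. We show that this saving is available for every positive semidefinite kernel $K$ with $K(x,x)\le1$. A deterministic and mergeable algorithm reads $a_1,\ldots,a_n$ once, stores $O(\eps^{-1}\log^3 n)$ points, and returns $O(1/\eps)$ points $b_j$ with signed weights $w_j$ such that
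\[
\Big|\sum_i K(a_i,x)-\sum_j w_jK(b_j,x)\Big|\le\eps n\qquad\text{for all }x.
\]
The number of points does not depend on the dimension $d$. For the Gaussian kernel, earlier summaries need about $\min\{\sqrt d/\eps,1/\eps^2\}$ points, which is unavoidable for subsets of the input. The general algorithm searches over queries. For Gaussian kernels, moment tensors and analytic functions of the inner product we also give deterministic polynomial time algorithms that use $\tilde O(d/\eps+1/\eps^3)$ space.

We prove that $\Omega(d/\eps)$ bits are necessary, and we classify the Lipschitz functions $\sigma(\ip ax)$ on the unit ball that admit the saving. Up to boundary cases, space $d/\eps^{1+o(1)}$ is possible exactly when $\sigma$ is analytic in the complex unit disk, and the exponent $2$ of sampling can be improved exactly when $\sigma$ is real-analytic.
\end{abstract}

\section{Introduction}

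Many statistics of a data set $A=(a_1,\ldots,a_n)$ are sums of the form $f_A(x)=\sum_iK(a_i,x)$, where $x$ is a query. Examples are item frequencies, variances, higher moments, kernel density estimates and the training loss of a linear model. When $A$ arrives as a stream, one wants a small sketch that recovers $f_A(x)$ to within $\eps n$. The guarantee should hold for all $x$ at once, because the queries are often chosen by an optimizer that looks at the sketch.

There are three general approaches for data in $\R^d$. The first is \emph{sampling}, which keeps $O(1/\eps^2)$ rows \cite{LMST}. The second is \emph{random features} \cite{RR}, which keeps about $d/\eps^2$ counters if all queries must be correct. The third is \emph{discrepancy}, which keeps about $\sqrt d/\eps$ carefully chosen rows \cite{PT,KL}. Phillips and Tai \cite{PT} showed that a subset of the input needs $\Omega(\min\{\sqrt d/\eps,1/\eps^2\})$ rows for the Gaussian kernel. So in high dimension all three approaches use about $d/\eps^2$ space.

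For one function we know better. When $K(a,x)=\ip ax^2$, the Frequent Directions algorithm of Ghashami, Liberty, Phillips and Woodruff \cite{GLPW} needs only $O(d/\eps)$ space, and they prove this optimal. Its analysis rests on the singular value decomposition, so the saving appears to be special to quadratic forms.

In this paper we show that the saving holds for every positive semidefinite kernel. We make it efficient for the Gaussian kernel and for analytic functions of the inner product, we prove a matching lower bound, and we determine for which functions of the inner product the saving stops.

\subsection{Notations and preliminaries}

A \emph{kernel} on a set $\X$ is a function $K(a,x)=\ip{\phi(a)}{\phi(x)}$, where $\phi$ maps $\X$ into the unit ball of a Hilbert space. Equivalently, $K$ is positive semidefinite and $K(x,x)\le1$. For a set $B$ of points $b_j$ with weights $w_j$ we write $f_B(x)=\sum_jw_jK(b_j,x)$. Input rows have weight $1$, and $\|f\|_\infty$ is the supremum of $|f|$ over queries.

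We also consider $K(a,x)=\sigma(\ip ax)$ for a continuous $\sigma:[-1,1]\to\R$. This need not be a kernel. In this case rows and queries lie in the unit ball of $\R^d$. Let $S_\sigma(d,\eps)$ be the least $S$ for which there is a list of $2^S$ functions such that every $f_A/n$, for every $n$, is within $\eps$ of a member of the list. This is the number of bits in the best offline sketch. Randomization does not help much. If a sketch succeeds with probability $2/3$, then some seed succeeds on two thirds of a maximal $2\eps$-separated family. So it has at least $S_\sigma(d,2\eps)-O(1)$ bits.

The operator, Frobenius and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. The projection on a subspace $V$ is $P_V$, and $P_V^\perp=I-P_V$. As in \cite{GLPW}, a word holds a real number, and we count arithmetic operations and allow exact SVDs. A kernel value can be computed from inner products at unit cost. We assume $0<\eps\le1$ and that $n\ge2$ is known; an upper bound suffices. The notation $\tilde O$ hides powers of $\log(n/\eps)$.

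\subsection{Connection to Frequent Items and Frequent Directions}

The algorithm of Misra and Gries \cite{MG} sketches the kernel $\mathbf 1[a=x]$ with $1/\eps$ counters. Frequent Directions sketches the kernel $\ip ax^2$ with $1/\eps$ vectors. The following observation explains both rates without using coordinates or eigenvectors.

A sample of $\ell$ rows approximates $\sum_i\phi(a_i)$ with a residual of Hilbert norm $n/\sqrt\ell$. Suppose some query $x$ sees an error larger than $n/\ell$. Adding \emph{the query itself} to the sketch, with weight $\pm n/\ell$, lowers the squared norm of the residual by $(n/\ell)^2$. This can happen only $\ell$ times. So $2\ell$ points give error $n/\ell$. The added points need not be input rows, which is why the lower bound for subsets does not apply.

\subsection{Main results}

\begin{theorem}\label{thm:all}
Let $K$ be any kernel on any set. Algorithm~\ref{alg:kfd} is deterministic and mergeable. It makes one pass, stores $O(\eps^{-1}\log^3(2+\eps n))$ points, and returns a set $B$ of at most $2\lceil4/\eps\rceil$ points with signed weights such that $\|f_A-f_B\|_\infty\le\eps n$.
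\end{theorem}

For a Lipschitz kernel on the unit ball we may round rows and queries to an $\eps$-net, so the space is $\tilde O(d/\eps)$ bits. Algorithm~\ref{alg:kfd} has to find a point where a given signed sum of kernels exceeds a threshold, or learn that there is none. On a finite domain, enumeration does this in small space, but not in time polynomial in $d$. The next two theorems need no search.

\begin{theorem}\label{thm:fast}
Let $\sigma(t)=\sum_{j\ge0}c_jt^j$ with $\Lambda=\sum_jj|c_j|<\infty$, and let $\ell\ge2$. Algorithm~\ref{alg:fast} is deterministic and mergeable. It makes one pass and returns a set $B$ with nonnegative weights such that, for all $\|x\|\le1$,
\[
|f_A(x)-f_B(x)|\le2\Lambda n/\ell .
\]
It uses $O(d\ell+\ell^3\log^3n)$ words and $O(d\ell)+\poly(\ell\log n)$ amortized operations per row.
\end{theorem}

The terms that depend on $d$ are those of Frequent Directions, with no logarithmic loss. Taking $\sigma(t)=t^p$ approximates the moment tensor $\sum_ia_i^{\otimes p}$ to within $2pn/\ell$ in every direction.

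\begin{theorem}\label{thm:gauss}
For the Gaussian kernel $e^{-\|a-x\|^2/2}$ on all of $\R^d$, error $\eps n$ on all queries is achieved by a deterministic, mergeable, one-pass, polynomial time algorithm that uses $\tilde O(d/\eps+1/\eps^3)$ words.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every continuous $\sigma$ that is not affine there is a constant $C$ such that $S_\sigma(d,\eps)\ge d/(C\eps)$ whenever $\eps\le1/C$ and $d\ge C/\eps$. The same bound holds for the Gaussian kernel.
\end{theorem}

For these functions, Theorem~\ref{thm:all} is therefore optimal up to logarithmic factors when $d\ge C/\eps$. The same is true of Theorems~\ref{thm:fast} and~\ref{thm:gauss} when $d\ge1/\eps^2$.

Finally we ask how far the phenomenon reaches. Define the \emph{sketching exponent} $\theta(\sigma)$ as the infimum of all $\theta$ such that $S_\sigma(d,\eps)=O(d/\eps^\theta)$ uniformly in $d$ and $\eps$. Frequent Directions has exponent $1$ and sampling has exponent $2$.

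\begin{theorem}\label{thm:class}
Let $\sigma$ be Lipschitz on $[-1,1]$ and not affine. Then $1\le\theta(\sigma)\le2$, and the following hold.
\begin{enumerate}
\item If $\sigma$ extends holomorphically to a disk $|z|<R$ with $R>1$, then $\theta(\sigma)=1$. If its restriction to $(-1,1)$ does not extend to the disk $|z|<1$, then $\theta(\sigma)>1$.
\item If $\sigma$ is real-analytic on $[-1,1]$, then $\theta(\sigma)<2$. If it is not real-analytic on $(-1,1)$, then $\theta(\sigma)=2$.
\end{enumerate}
The bounds $\theta(\sigma)>1$ and $\theta(\sigma)=2$ remain true if the sketch is allowed any fixed power of $d$.
\end{theorem}

All our error bounds are additive. They generalize the case $k=0$ of the covariance bound in \cite{GLPW}, for rows of bounded norm. We do not prove an analogue of its dependence on the tail $\|A-A_k\|_F^2$.

\subsection{Practical Implications}

Because the bounds are uniform, any optimization over $x$ can be run on the sketch at an additive cost of $2\eps n$. This covers finding a mode of a density estimate, finding a direction of large skewness, and fitting a linear model.

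Theorem~\ref{thm:class} shows that the choice of loss matters. The logistic loss for models of norm at most $R$ is $\sigma(t)=\ln(1+e^{-Rt})$, whose nearest singularities are at $t=\pm i\pi/R$. Its exponent is $1$ for $R<\pi$, and lies strictly between $1$ and $2$ for every $R>\pi$. For the ReLU, and for the hinge loss $\max\{0,1-Rt\}$ with $R>1$, no sketch has a better exponent than sampling.

\section{Frequent Directions for Kernels}\label{sec:kfd}

The algorithm keeps buffers $B_0,B_1,\ldots$ of signed points. A point $b$ with sign $s$ in $B_j$ has weight $s2^j$, and we call $s\phi(b)$ its feature. A full buffer is compressed in two stages. First, half of its points are dropped. Then the queries that were hurt too much are added as new points. Every vector below is a combination of stored features, so every inner product is a sum of kernel values.

\begin{lemma}[Halving \cite{KL}]\label{lem:halve}
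Given $u_1,\ldots,u_m$ of norm at most $1$, one can find $I\subseteq[m]$ with $|I|\le m/2$ and $\|\sum_tu_t-2\sum_{t\in I}u_t\|^2\le m$.
\end{lemma}
\begin{proof}
Choose signs $\chi_t$ in order, so that $\ip{\chi_tu_t}{\sum_{s<t}\chi_su_s}\le0$. Then $\|\sum_t\chi_tu_t\|^2\le m$. Let $I$ be the smaller sign class.
\end{proof}

\begin{algorithm}
\caption{\label{alg:kfd}\textsc{Kernel Frequent Directions}}
\begin{algorithmic}
\STATE \textbf{Input:} $\eps$, rows $a_1,\ldots,a_n$
\STATE $h\leftarrow\max\{1,\lceil\log_2(\eps n)\rceil\}$, \ $m\leftarrow\lceil4h(h+1)/\eps\rceil$, \ all buffers empty
\FOR{$i=1,\ldots,n$}
\STATE Insert $a_i$ into $B_0$ with sign $+$
\WHILE{some $B_j$ holds at least $m$ points}
\STATE Remove $m$ of them, with features $u_1,\ldots,u_m$ \hfill \# a compression at level $j$
\STATE Find $I$ by Lemma~\ref{lem:halve} and insert the signed points indexed by $I$ into $B_{j+1}$
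\STATE $r\leftarrow\sum_tu_t-2\sum_{t\in I}u_t$
\WHILE{some $x$ has $|\ip r{\phi(x)}|>h+1$}
\STATE $s\leftarrow\sgn\ip r{\phi(x)}$; \ insert $x$ into $B_{j+1}$ with sign $s$; \ $r\leftarrow r-2s\phi(x)$
\ENDWHILE
\ENDWHILE
\ENDFOR
\STATE \textbf{return} the result of Lemma~\ref{lem:offline}(b) on $\bigcup_jB_j$ with $\ell=\lceil4/\eps\rceil$
\end{algorithmic}
\end{algorithm}

\subsection{Error Bound}

We begin with the offline statement. Part (a) is Maurey's lemma \cite{Pisier}.

\begin{lemma}\label{lem:offline}
Let $B$ have total absolute weight $W$, and let $\ell\ge1$.
\begin{enumerate}
\item[(a)] One can pick $\ell$ points of $B$, with repetition, and give them weight $W/\ell$ and their original signs, so that the weighted sum of features changes by at most $W/\sqrt\ell$ in norm.
\item[(b)] There is a set $B'$ of at most $2\ell$ points with weights $\pm W/\ell$ such that $\|f_B-f_{B'}\|_\infty\le W/\ell$.
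\end{enumerate}
\end{lemma}
\begin{proof}
Scale so that $W=1$. Let $u_i=\sgn(w_i)\phi(b_i)$ and $\mu=\sum_i|w_i|u_i$. For any vector $y$, the $|w_i|$-weighted average of $\|y+\mu-u_i\|^2$ is at most $\|y\|^2+1$. Choosing the best index $\ell$ times gives $\|\sum_{t\le\ell}(\mu-u_{i_t})\|^2\le\ell$, which is (a).

For (b), let $r=\mu-\frac1\ell\sum_tu_{i_t}$, so that $\|r\|^2\le1/\ell$. The current error at $x$ is $\ip r{\phi(x)}$. While some $x$ has error of absolute value above $1/\ell$ and sign $s$, add $x$ with weight $s/\ell$. This replaces $r$ by $r-s\phi(x)/\ell$ and lowers $\|r\|^2$ by more than $2/\ell^2-1/\ell^2$. So there are at most $\ell$ additions.
\end{proof}

Part (b) can double the total weight, so it cannot simply be iterated along a stream. Algorithm~\ref{alg:kfd} uses a higher threshold to keep this growth small. Let $B$ be the union of the buffers, and let $n_j$ be the number of points ever inserted into $B_j$.

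\begin{property}\label{p1}
A compression at level $j$ inserts at most $\frac m2(1+\frac1{2h})$ points into $B_{j+1}$ and changes $f_B$ by at most $2^j(h+1)$ at every query.
\end{property}
\begin{proof}
Initially $\|r\|^2\le m$. Each step of the inner loop lowers $\|r\|^2$ by more than $4(h+1)-4=4h$, so there are at most $m/(4h)$ steps. The change in $f_B(x)$ is $-2^j\ip r{\phi(x)}$ for the final $r$.
\end{proof}

\begin{property}\label{p2}
For $j\le h$ we have $n_j\le2^{1-j}n$. No compression occurs at level $h$ or above.
\end{property}
\begin{proof}
There are at most $n_j/m$ compressions at level $j$. Hence $n_{j+1}\le\frac12(1+\frac1{2h})n_j$, and $(1+\frac1{2h})^h<2$. In particular $n_h\le2/\eps<m$.
\end{proof}

\begin{property}\label{p3}
The total absolute weight of $B$ is at most $2n$.
\end{property}
\begin{proof}
A compression at level $j$ adds at most $2^jm/(2h)$ to it. By Property~\ref{p2}, each of the $h$ levels adds at most $n/h$ in total.
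\end{proof}

By Properties~\ref{p1} and~\ref{p2}, the error accumulated during the stream is at most
\[
\sum_{j<h}\frac{n_j}m\,2^j(h+1)\le\frac{2h(h+1)n}m\le\frac{\eps n}2 .
\]
By Property~\ref{p3}, the final step adds at most $2n/\ell\le\eps n/2$. The buffers hold $O(hm)=O(h^3/\eps)$ points. Together with Section~\ref{sec:merge}, this proves Theorem~\ref{thm:all}.

\section{Polynomial Running Time}

We now avoid the search. The idea is to run the shrinking step of Frequent Directions on the \emph{gradient} of $f_B$. This confines the points to $O(\ell)$ dimensions, where we can afford to store many of them.

Let $\sigma$ and $\Lambda>0$ be as in Theorem~\ref{thm:fast}. We may assume $c_0=0$. Indeed, the algorithm never raises the total weight above $n$, and placing the missing weight at the origin makes the constant terms cancel. In this section, until Section~\ref{sec:gauss}, let
\[
\phi(a)=\bigoplus_{j\ge1}\sqrt{j|c_j|}\,a^{\otimes(j-1)},\qquad
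\psi(x)=\bigoplus_{j\ge1}\sgn(c_j)\sqrt{j|c_j|}\,x^{\otimes(j-1)} .
\]
On the unit ball both have norm at most $\sqrt\Lambda$, and $\ip{\phi(a)}{\psi(x)}=\sigma'(\ip ax)$. The operator
\[
G_B=\sum_iw_i\,b_i\,\phi(b_i)^T\qquad\text{satisfies}\qquad\nabla f_B(x)=G_B\,\psi(x).
\]
We never form $G_B$. With $\kappa(t)=\sum_{j\ge1}j|c_j|t^{j-1}$, its singular values and left singular vectors come from
\begin{equation}\label{eq:gram}
G_BG_B^T=\sum_{i,i'}w_iw_{i'}\,\kappa(\ip{b_i}{b_{i'}})\,b_ib_{i'}^T .
\end{equation}

The sketch stores an orthonormal basis of a subspace $V$, and buffers of points of $V$ given by their coordinates. A point in $B_j$ has weight $2^j$, and $B$ is the union of the buffers.

\begin{algorithm}
\caption{\label{alg:fast}\textsc{Gradient Frequent Directions}}
\begin{algorithmic}
\STATE \textbf{Input:} $\ell$, rows $a_1,\ldots,a_n$ in the unit ball
\STATE $h\leftarrow\lceil\log_2n\rceil$, \ $m\leftarrow4h^2\ell^2$, \ $V\leftarrow\{0\}$, \ all buffers empty
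\FOR{$i=1,\ldots,n$}
\STATE Insert $a_i$ into $B_0$ and extend $V$ to contain it
\IF{$\dim V\ge2\ell$}
\STATE Compute the singular values $s_1\ge s_2\ge\cdots$ and left singular vectors $v_k$ of $G_B$
\STATE $\delta\leftarrow s_\ell$, \ $M\leftarrow\sum_{k:\,s_k>\delta}(1-\delta/s_k)\,v_kv_k^T$
\STATE Replace every stored point $b$ by $Mb$, and $V$ by the range of $M$ \hfill \# a shrink
\ENDIF
\WHILE{some $B_j$ holds at least $m$ points}
\STATE Remove $m$ of them and apply Lemma~\ref{lem:halve} to the operators $b\,\phi(b)^T/\sqrt\Lambda$
\STATE Insert the selected points into $B_{j+1}$ \hfill \# a halving at level $j$
\ENDWHILE
\ENDFOR
\STATE \textbf{return} $B$
\end{algorithmic}
\end{algorithm}

Lemma~\ref{lem:halve} is applied with the Frobenius inner product. Since $0\preceq M\preceq I$, all stored points stay in the unit ball.

\begin{property}\label{p4}
A shrink changes $f_B$ by at most $\delta\sqrt\Lambda$ at every query.
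\end{property}
\begin{proof}
The new function is $f_B(Mx)$. The singular values of $(I-M)G_B$ are $\min\{s_k,\delta\}$. The points $x_t=Mx+t(I-M)x$ for $0\le t\le1$ lie in the unit ball, so
\[
|f_B(x)-f_B(Mx)|=\Big|\int_0^1x^T(I-M)G_B\,\psi(x_t)\,dt\Big|\le\delta\sqrt\Lambda .\qedhere
\]
\end{proof}

\begin{property}\label{p5}
A shrink lowers $\|G_B\|_*$ by at least $\ell\delta$.
\end{property}
\begin{proof}
We have $\phi(Mb)=\Gamma\phi(b)$ for the contraction $\Gamma=\bigoplus_jM^{\otimes(j-1)}$. So the new operator is $MG_B\Gamma^T$. Its nuclear norm is at most $\|MG_B\|_*=\sum_k\max\{s_k-\delta,0\}\le\|G_B\|_*-\ell\delta$.
\end{proof}

\begin{property}\label{p6}
All halvings together change $f_B$ by at most $\Lambda n/(2\ell)$ at every query, and raise $\|G_B\|_*$ by at most $n\sqrt\Lambda/2$.
\end{property}
\begin{proof}
A halving at level $j$ changes $G_B$ by an operator $E$ with $\|E\|_F\le2^j\sqrt{\Lambda m}$. At most $2^{-j}n$ points ever enter $B_j$. So there are at most $n/(2^jm)$ halvings at level $j$, and none at levels $j\ge h$. Summing over all halvings,
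\[
\sum\|E\|_F\le hn\sqrt{\Lambda/m}=n\sqrt\Lambda/(2\ell).
\]
Since $f_B(0)=0$, the change in $f_B(x)$ is $\int_0^1x^TE\,\psi(tx)\,dt$, of absolute value at most $\sqrt\Lambda\|E\|_F$. The range of $E$ lies in $V$, so $\|E\|_*\le\sqrt{2\ell}\,\|E\|_F\le\ell\|E\|_F$.
\end{proof}

An insertion causes no error and raises $\|G_B\|_*$ by at most $\sqrt\Lambda$. Let $\Delta$ be the sum of $\delta$ over all shrinks. The nuclear norm is nonnegative, so Properties~\ref{p5} and~\ref{p6} give $\ell\Delta\le\frac32n\sqrt\Lambda$. By Properties~\ref{p4} and~\ref{p6},
\[
\|f_A-f_B\|_\infty\le\Delta\sqrt\Lambda+\frac{\Lambda n}{2\ell}\le\frac{2\Lambda n}\ell .
\]

The basis takes $O(d\ell)$ words. The $O(hm)$ points take $O(\ell)$ words each. Extending the basis costs $O(d\ell)$ per row. A shrink leaves $\dim V<\ell$, so shrinks are at least $\ell$ rows apart, and each spends $O(d\ell^2)$ operations on the new basis. Everything else, including \eqref{eq:gram}, is done in coordinates in $\poly(\ell h)$ time. Together with the next subsection, this proves Theorem~\ref{thm:fast}.

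\subsection{Parallelization and Merging Sketches}\label{sec:merge}

Both algorithms are mergeable in the sense of \cite{ACHPWY}, with parameters set from the total $n$. To merge two sketches, unite their buffers level by level. For Algorithm~\ref{alg:fast}, also take the sum of the two subspaces and shrink if its dimension is at least $2\ell$. Then run the loop that reduces full buffers.

The proofs hold for any order of merges. We count insertions into each level over all machines, where uniting buffers is not an insertion. As the potential we use the sum of $\|G_B\|_*$ over all current sketches, which does not increase when buffers are united.

\subsection{The Gaussian Kernel on All of $\R^d$}\label{sec:gauss}

Here $K(a,x)=e^{-\|a-x\|^2/2}=\ip{\phi(a)}{\phi(x)}$, and neither rows nor queries are bounded.

\begin{lemma}\label{lem:gauss}
Let $B$ have nonnegative weights of total at most $W$, and let $0<\eta\le1/2$. In deterministic polynomial time one can find a set $B'$ with nonnegative weights of total at most $W$ such that $\|f_B-f_{B'}\|_\infty\le4\eta W$. It has at most $\lceil\eta^{-2}\rceil$ points, which span $O(\eta^{-1}\sqrt{\log(1/\eta)})$ dimensions.
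\end{lemma}
\begin{proof}
First apply Lemma~\ref{lem:offline}(a) to keep $\lceil\eta^{-2}\rceil$ points, with error at most $\eta W$.

Next let $\rho=\sqrt{2\ln(1/\eta)}$, so that $K\le\eta$ beyond distance $\rho$. While some unmarked point has more than $\eta W$ unmarked weight within distance $2\rho$, call it a center and mark all points within that distance. There are at most $1/\eta$ centers. At the end, any ball of radius $\rho$ holds at most $\eta W$ unmarked weight. So the unmarked points contribute at most $2\eta W$ to any query, and we delete them. Let $f$ be the sum over the remaining points $b_i$, and let $V_0$ be the span of the centers. Then $\|P_{V_0}^\perp b_i\|\le2\rho$.

The operator $G=\sum_iw_i(P_{V_0}^\perp b_i)\phi(b_i)^T$ has $\|G\|_*\le2\rho W$. Let $V$ be spanned by $V_0$ and the top $\lceil3\rho/\eta\rceil$ left singular vectors of $G$, computed as in \eqref{eq:gram}. Then $\|P_V^\perp G\|\le\frac23\eta W$. Let $B'$ consist of the points $P_Vb_i$ with weights $w_ie^{-\|P_V^\perp b_i\|^2/2}$.

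Write a query as $x=u+z$ with $u\in V$ and $z\perp V$, and let
\[
g(t)=e^{-\|z\|^2/2}\sum_iw_iK(b_i,u)\,e^{t\ip{b_i}z}.
\]
Then $g(1)=f(x)$ and $g(0)=f_{B'}(x)$. Moreover,
\[
g'(t)=e^{-(1-t^2)\|z\|^2/2}\sum_iw_i\ip{b_i}zK(b_i,u+tz)=e^{-(1-t^2)\|z\|^2/2}\;z^TG\,\phi(u+tz).
\]
Since $1-t^2\ge1-t$, we have $\|z\|\int_0^1e^{-(1-t^2)\|z\|^2/2}dt\le\min\{\|z\|,2/\|z\|\}\le\sqrt2$. Therefore $|g(1)-g(0)|\le\sqrt2\,\|P_V^\perp G\|\le\eta W$.
\end{proof}

To prove Theorem~\ref{thm:gauss}, keep at most one summary of $2^j$ rows for each $j$. A single row is a summary with $j=0$. Whenever two summaries have the same $j$, in a stream or in a merge, unite them and apply Lemma~\ref{lem:gauss} with $W=2^{j+1}$ and $\eta=\eps/(4\log_2n)$. Each of the at most $\log_2n$ levels contributes error at most $4\eta n$. Each summary is stored as a basis and coordinates, in $\tilde O(d/\eta+1/\eta^3)$ words.

\subsection{A Randomized Variant}

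With randomness, polynomial time is possible without the term $1/\eps^3$. Every continuous shift-invariant kernel has the form $K(a,x)=\E_\omega[z_\omega(a)z_\omega(x)]$ with $|z_\omega|\le\sqrt2$ \cite{RR}. We treat the random features $z_\omega$ as shared randomness, whose description is not counted.

\begin{proposition}\label{prop:rand}
For such a kernel on a finite domain $\X$, a one-pass sketch of $O(1/\eps)$ rows and $O(\eps^{-1}\log|\X|)$ counters answers all queries to within $\eps n$ with probability at least $2/3$. It needs no search.
\end{proposition}
\begin{proof}
Keep a set $B$ of $\ell=\lceil7/\eps\rceil$ independent uniform samples, each of weight $n/\ell$. For each random feature keep the counter $\sum_iz_\omega(a_i)$. These determine $r(\omega)=\sum_iz_\omega(a_i)-\frac n\ell\sum_{b\in B}z_\omega(b)$. By Markov's inequality, $\E_\omega r(\omega)^2\le6n^2/\ell$ with probability at least $5/6$ over $B$. In that case $r(\omega)z_\omega(x)$ has mean $f_A(x)-f_B(x)$ and variance at most $12n^2/\ell$. An average over $\ell$ features is within $7n/\ell$ of this mean with probability at least $3/4$. The median of $O(\log|\X|)$ averages is this accurate for all $x$ with probability at least $5/6$. Add it to $f_B(x)$.
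\end{proof}

\section{Space Lower Bounds}

We first prove Theorem~\ref{thm:lower} by a collision argument. We then prove Theorem~\ref{thm:class}, whose lower bounds need a different idea.

\subsection{A Lower Bound for Every Non-Affine Function}

Since $\sigma$ is continuous and not affine, there are $s_0$ and $\beta>0$ with $|s_0|+\beta<1$ and $\sigma(s_0+\beta)+\sigma(s_0-\beta)\ne2\sigma(s_0)$. Let $\chi$ be a smooth probability density supported in $|s|<1-\beta$, close enough to $s_0$ that
\[
g(t)=\frac12\int\chi(s)\big[\sigma(s+\beta t)+\sigma(s-\beta t)-2\sigma(s)\big]\,ds
\]
has $g(1)\ne0$. The function $g$ is smooth and even, and $g(0)=0$. So $|g(t)|\le C_0t^2$ on $[-1,1]$. Put $\ell=\lfloor|g(1)|/(4\eps)\rfloor$.

To an orthonormal frame $U=(u_1,\ldots,u_\ell)$ in $\R^{d-1}$ associate the $2\ell$ unit rows $(\sqrt{1-\beta},\pm\sqrt\beta\,u_i)$. For a unit vector $y$ and $|s|<1-\beta$, the query $(s/\sqrt{1-\beta},\sqrt\beta\,y)$ lies in the unit ball. Averaging $f_A/n$ at these queries over $s\sim\chi$ gives
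\[
\int\chi\sigma+\frac1\ell\sum_ig(\ip{u_i}y).
\]
Suppose two frames $U$ and $U'$ are served by the same member of the list. Then their sums $\sum_ig(\ip{u_i}y)$ and $\sum_ig(\ip{u'_i}y)$ differ by at most $2\eps\ell\le|g(1)|/2$. At $y=u'_j$ the second sum equals $g(1)$. Hence
\begin{equation}\label{eq:collide}
\sum_i\ip{u_i}{u'_j}^2\ge\frac{|g(1)|}{2C_0}\qquad\text{for every }j\le\ell .
\end{equation}

Draw $U$ and $U'$ independently and uniformly. Given $U$ and $u'_1,\ldots,u'_{j-1}$, the vector $u'_j$ is uniform on the sphere of a subspace of dimension at least $d-\ell$. The square root of the left side of \eqref{eq:collide} is a $1$-Lipschitz function of $u_j'$ with mean at most $\sqrt{\ell/(d-\ell)}$. When $d/\ell$ is a large enough constant, concentration on the sphere bounds the conditional probability of the $j$th inequality by $2^{-cd}$, where $c>0$ depends only on $\sigma$. So a collision has probability at most $2^{-cd\ell}$. With a list of size $2^S$, it has probability at least $2^{-S}$. Thus $S\ge cd\ell$.

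The rows used are unit vectors, for which the Gaussian kernel equals $e^{-(1+\|x\|^2)/2}e^{\ip ax}$. So the Gaussian case follows from the case $\sigma(t)=e^t$. This proves Theorem~\ref{thm:lower}.

\subsection{Upper Bounds on the Exponent}

Suppose $\sigma=p+q$, where $p=\sum_jc_jt^j$ has $\sum_jj|c_j|\le\Lambda$ and $q$ is $\lambda$-Lipschitz. We claim that
\begin{equation}\label{eq:upper}
S_\sigma(d,\eps)=O\Big(d\,\Big(1+\frac\Lambda\eps+\frac{\lambda^2}{\eps^2}\Big)\log\Big(2+\frac{\Lambda+\lambda}\eps\Big)\Big).
\end{equation}
Constant terms cost nothing, so assume $p(0)=q(0)=0$. Split $p=p_+-p_-$ by the signs of the coefficients. Each $p_\pm(\ip ax)/\Lambda$ is a $1$-Lipschitz kernel, so Lemma~\ref{lem:offline}(b) handles it with $O(1+\Lambda/\eps)$ signed points. For $q$, symmetrization and the contraction inequality \cite[Theorem 4.12]{LT} show that a uniform sample of $N$ rows has expected uniform error at most $4\lambda/\sqrt N$. Rounding all points to a net of radius $\Theta(\eps/(\Lambda+\lambda))$ gives \eqref{eq:upper}.

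Taking $p=0$ gives $\theta(\sigma)\le2$, and Theorem~\ref{thm:lower} gives $\theta(\sigma)\ge1$. If $\sigma$ extends to a disk of radius above $1$, taking $q=0$ gives $\theta(\sigma)=1$.

If $\sigma$ is real-analytic on $[-1,1]$, its Chebyshev coefficients decay geometrically \cite[Theorem 8.1]{Tref}. The $j$th Chebyshev polynomial is $j^2$-Lipschitz, and its coefficients have absolute sum at most $(1+\sqrt2)^j$. Truncating at degree $m$ therefore gives $\Lambda=O(3^m)$ and $\lambda=O(3^{-\alpha m})$ for some $\alpha>0$. With $m=\lfloor\frac12\log_3(1/\eps)\rfloor$ we get $\theta(\sigma)\le\max\{3/2,2-\alpha\}<2$.

\subsection{Intuition for the Main Lower Bound}

A distribution of rows on the sphere can be perturbed by any spherical harmonic of degree $j$. There are $D_j$ independent perturbations of this kind, and each moves $f_A/n$ by an eigenvalue $\lambda_j$ of $\sigma$. A sketch with error below $|\lambda_j|$ must remember all of them. So a small sketch forces the eigenvalues to be small.

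In a fixed dimension this only says that $\sigma$ has some derivatives. We instead let the dimension grow in proportion to the degree. Then $D_j$ is exponential in $j$, and $\sigma$ is approximated by polynomials at an exponential rate. As in Bernstein's classical theorem, this forces analyticity.

\subsection{Proof of the Main Lower Bound}

Fix a dimension $k\ge3$. Let $\mu$ be the uniform probability measure on the unit sphere of $\R^k$. Let $\nu_k$ be the law of one coordinate, whose density is proportional to $(1-t^2)^{(k-3)/2}$. We use the following standard facts \cite[Chapter 2]{AH}.
\begin{itemize}
\item The space $\mathcal H_j$ of spherical harmonics of degree $j$ has dimension $D_j$, where $\binom{j+k-2}j\le D_j\le\binom{j+k-1}j$.
\item The Gegenbauer polynomials $P_j$, normalized by $P_j(1)=1$, form an orthogonal basis of $L^2(\nu_k)$ with $\|P_j\|^2=1/D_j$.
\item (Funk--Hecke.) Let $\lambda_j=\int\sigma P_j\,d\nu_k$. Then $\int\sigma(\ip ax)Y(a)\,d\mu(a)=\lambda_jY(x)$ for $Y\in\mathcal H_j$ and $\|x\|=1$.
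\item (Laplace.) $P_j(z)=\E\,(z+i\sqrt{1-z^2}\,\xi)^j$, where $\xi\sim\nu_{k-1}$.
\end{itemize}
The moments of $\xi$ are at most those of a Gaussian of variance $1/(k-1)$. So for complex $|z|\le1$,
\begin{equation}\label{eq:disk}
|P_j(z)|\le\E(1+\sqrt2|\xi|)^j\le\min\big\{(1+\sqrt2)^j,\ 2e^{j^2/(k-1)}\big\}.
\end{equation}

\begin{lemma}\label{lem:harm}
If $j\ge1$ and $\lambda_j\ne0$, then $S_\sigma(k,|\lambda_j|/8)\ge D_j/2$.
\end{lemma}
\begin{proof}
Let $\eps=|\lambda_j|/8$ and fix a list of size $2^S$. For every probability measure $\pi$ on the ball, the function $\int\sigma(\ip ax)\,d\pi(a)$ is a uniform limit of functions $f_A/n$. So it is also within $\eps$ of the list.

Let $Y\in\mathcal H_j$ have $L^2(\mu)$ norm at most $1$. Its positive and negative parts have equal mass, at most $1/2$. Adding the same point mass at the origin to both writes $Y\mu$ as a difference of two probability measures. By Funk--Hecke, $\lambda_jY$ is uniformly within $2\eps$ of a difference of two members of the list. So the unit ball of $\mathcal H_j$ is covered by $2^{2S}$ sets of diameter at most $4\eps/|\lambda_j|=1/2$. Comparing volumes gives $2^{2S}\ge2^{D_j}$.
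\end{proof}

Scale $\sigma$ so that $|\sigma|\le1$. Suppose that for some $1\le\theta<2$ and some $C$,
\begin{equation}\label{eq:hyp}
S_\sigma(d,\eps)\le Cd^C\eps^{-\theta}\qquad\text{for all }d\text{ and }\eps .
\end{equation}
Fix an integer $L\ge2$, and put $\tau=L^{-1/2}$ and $\gamma=2/\theta-1>0$. For each $m$, work in dimension $k=Lm+2$ and define the polynomials
\[
q_m=\sum_{j\le m}\lambda_jD_jP_j,\qquad u_m=q_{m+1}-q_m .
\]
Each $q_m$ is formed in its own dimension, and $\deg u_m\le m+1$. We write $X\lesssim Y$ if $X\le C'm^{C'}Y$ for all large $m$, where $C'$ depends only on $C$, $\theta$ and $L$. Lemma~\ref{lem:harm} and \eqref{eq:hyp} give, uniformly in $j\ge0$,
\begin{equation}\label{eq:eig}
|\lambda_j|\lesssim D_j^{-1/\theta}.
\end{equation}

\begin{lemma}\label{lem:small}
We have $\|\sigma-q_m\|_{L^2[-\tau,\tau]}\lesssim(2L^{-\gamma})^{m/2}$ and $\max_{|z|\le\tau}|u_m(z)|\lesssim(4L^{-\gamma/2})^m$.
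\end{lemma}
\begin{proof}
For $j>m$ we have $D_j\ge\binom{j+Lm}j\ge\binom{j+Lm}m\ge(L+j/m)^m$. By \eqref{eq:eig},
\[
\|\sigma-q_m\|^2_{L^2(\nu_k)}=\sum_{j>m}\lambda_j^2D_j\lesssim\sum_{j>m}D_j^{-\gamma}\le\int_0^\infty(L+y/m)^{-\gamma m}\,dy\lesssim L^{-\gamma m}.
\]
On $[-\tau,\tau]$ the density of $\nu_k$ is at least $\frac12(1-1/L)^{Lm/2}\ge2^{-m-1}$. This gives the first bound, and hence the same bound for $\|u_m\|_{L^2[-\tau,\tau]}$.

Now expand $u_m(\tau z)$ in Legendre polynomials, which are the case $k=3$ of \eqref{eq:disk}. There are at most $m+2$ coefficients, each $\lesssim(2L^{-\gamma})^{m/2}$, and each polynomial is at most $(1+\sqrt2)^{m+1}$ on the unit disk. The second bound follows since $\sqrt2(1+\sqrt2)<4$.
\end{proof}

\begin{lemma}\label{lem:large}
We have $\max_{|z|\le1}|u_m(z)|\lesssim e^{\alpha m}$, where $\alpha=(1-1/\theta)\ln(e(L+2))+1/L$.
\end{lemma}
\begin{proof}
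For $j\le m$ we have $D_j\le\binom{m+k-1}m\le(e(L+2))^m$. By \eqref{eq:disk}, $|P_j(z)|\le2e^{m/L}$. By \eqref{eq:eig}, $|\lambda_j|D_j\lesssim D_j^{1-1/\theta}$. Summing over $j\le m$ bounds $q_m$, and therefore $u_m$.
\end{proof}

\paragraph{An exponent below $2$ forces real-analyticity.}
Choose $L$ so that $4L^{-\gamma/2}<1$. By Lemma~\ref{lem:small}, the polynomials $q_m$ converge uniformly on the disk $|z|\le\tau$, and their limit equals $\sigma$ on $[-\tau,\tau]$. So $\sigma$ is analytic at $0$.

For $|t_0|<1$ let $\beta=1-|t_0|$. The rows $(\sqrt{|t_0|},\sqrt\beta\,a)$ and queries $(\sgn(t_0)\sqrt{|t_0|},\sqrt\beta\,x)$ lie in the unit ball and have inner product $t_0+\beta\ip ax$. So $t\mapsto\sigma(t_0+\beta t)$ also satisfies \eqref{eq:hyp}, with a larger $C$. Hence $\sigma$ is analytic at every $t_0\in(-1,1)$.

\paragraph{Exponent $1$ forces analyticity in the disk.}
Suppose \eqref{eq:hyp} holds for every $\theta>1$, and fix $0<r<1$. Choose $L\ge4^8$ so large that $\tau<r$ and $e^{1/L}<r^{-1/4}$. Then choose $\theta\le4/3$ so close to $1$ that $e^\alpha<r^{-1/4}$. Now $\gamma\ge1/2$, so $4L^{-\gamma/2}\le L^{-1/8}=\tau^{1/4}$.

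Write $r=\tau^\omega$ with $0<\omega<1$. Hadamard's three-circle theorem and Lemmas~\ref{lem:small} and~\ref{lem:large} give
\[
\max_{|z|\le r}|u_m(z)|\lesssim(\tau^{m/4})^\omega(e^{\alpha m})^{1-\omega}\le(r^{1/4}e^\alpha)^m .
\]
So the $q_m$ converge uniformly on $|z|\le r$. The limit is holomorphic in $|z|<r$ and equals $\sigma$ near $0$. Since $\sigma$ is real-analytic on $(-1,1)$, the two agree on $(-r,r)$. As $r<1$ was arbitrary, $\sigma$ extends to the open unit disk. This completes the proof of Theorem~\ref{thm:class}.

\section{Related Work on Kernel Sketching and Streaming}

\paragraph{Error measures.}
We ask for accuracy on all queries. For one query fixed in advance, randomized discrepancy methods already achieve about $1/\eps$ points \cite{DM,CKW}. Making them uniform by a union bound costs a factor of about $\sqrt d$. Recent work on kernel sums \cite{MSW} and streaming attention \cite{CFIKKP} also concerns fixed queries. If error is measured in the Hilbert norm, which is stronger than the uniform norm, then orthogonal features show that $1/\eps^2$ points are needed.

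\paragraph{Sketch paradigms.}
The closest earlier results are the coresets of Phillips and Tai \cite{PT} and of Karnin and Liberty \cite{KL}. The latter treats analytic functions of the inner product and gives deterministic streaming algorithms that store $O(\sqrt d\,\eps^{-1}\log^2n)$ or $O(\eps^{-2}\log^3n)$ rows. Liberty, Andoni and Kleiner \cite{LAK} extend this approach to attention. All of these keep subsets of the input. Frequent Directions itself has been extended to matrix products \cite{MMG}, to kernel PCA through random features \cite{GPP}, and to tensors of low tubal rank \cite{YWWW}. Those works bound different errors.

\paragraph{Sources of the techniques.}
Lemma~\ref{lem:offline} combines Maurey's lemma with a greedy energy argument of the kind used by Frieze and Kannan \cite{FK}. Multiplying two square-root rates is a familiar device for bounding entropy numbers; see Carl \cite{Carl}. The buffer hierarchy follows \cite{MRL,KL}. The shrinking step and its accounting follow \cite{GLPW}, and a nuclear norm potential appears in \cite{MMG}. Bachmayr and Schneider \cite{BS} observed that shrinking one unfolding of a tensor does not raise the nuclear norms of compatible unfoldings, which is the mechanism behind Property~\ref{p5}. Choosing a subspace from gradients is the idea of active subspaces \cite{CDW}. Proposition~\ref{prop:rand} is a control variate argument. Spherical harmonics were used for lower bounds in fixed dimension in \cite{BLM,LLW}.

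\paragraph{Catalog of related bounds.}
Table~\ref{tbl} lists the bounds for error $\eps n$ on all queries. Three questions remain open here: whether deterministic polynomial time is possible without the term $1/\eps^3$, whether the logarithms in Theorem~\ref{thm:all} are needed, and the exact value of $\theta(\sigma)$ when it lies strictly between $1$ and $2$.

\begin{table}[h]
\centering
\caption{\label{tbl}Sketches for data in $\R^d$. Upper bounds are in words.}
\small
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Source}&\textbf{Function}&\textbf{Space}&\textbf{Remarks}\\
\hline
\cite{GLPW}&$\ip ax^2$&$O(d/\eps)$&deterministic, polynomial time\\
\cite{LMST}&any kernel&$O(d/\eps^2)$&randomized\\
\cite{KL}&any kernel&$\tilde O(d/\eps^2)$&deterministic, polynomial time\\
\cite{PT,KL}&Gaussian, analytic&$\tilde O(d^{3/2}/\eps)$&discrepancy\\
\hline\hline
Theorem~\ref{thm:all}&any kernel&$\tilde O(d/\eps)$&deterministic, uses search\\
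Theorem~\ref{thm:fast}&$\sum_jj|c_j|=O(1)$&$O(d/\eps)+\tilde O(1/\eps^3)$&deterministic, polynomial time\\
Theorem~\ref{thm:gauss}&Gaussian&$\tilde O(d/\eps+1/\eps^3)$&deterministic, polynomial time\\
Proposition~\ref{prop:rand}&shift-invariant on $[U]^d$&$O(d\log U/\eps)$&shared randomness, no search\\
Theorem~\ref{thm:lower}&non-affine $\sigma$, Gaussian&$\Omega(d/\eps)$ bits&any sketch, $d\ge C/\eps$\\
\hline
\end{tabular}
\end{table}

\end{document}
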